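\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\PP}{\mathbb P}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\F}{\mathcal F}\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}\newcommand{\m}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}\newcommand{\End}{\mathrm{End}}
\newcommand{\rk}{\operatorname{rk}}\newcommand{\im}{\operatorname{im}}
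\newcommand{\Nm}{\operatorname{Nm}}\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\geo}{\mathrm{geo}}

\title{Galois realizations of special linear groups\\ with three branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every prime power $q$ and all sufficiently large $n$, we realize $\SL_n(\FF_q)$ as the Galois group of a regular extension of $\QQ(t)$ which is ramified only at $0,1,\infty$. The same holds with $\FF_q$ replaced by any finite commutative ring, or by any order in a finite product of $p$-adic fields. The number of branch points is optimal, and so is the class of torsion-free local coefficient rings. The proof uses the multiplicative convolution with hypergeometric sheaves.
\end{abstract}

\tableofcontents

\section*{Introduction}

The multiplicative convolution
$$(f*g)(t)=\int f(x)\,g(t/x)\,\frac{dx}{x}$$
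has a property which the additive one lacks: if $f$ and $g$ are singular only at $0,1,\infty$, then so is $f*g$. For \'etale local systems $\F,\G$ on
$$S=\PP^1_\QQ\setminus\{0,1,\infty\},$$
the integral is replaced by the parabolic cohomology of $\F(x)\otimes\G(t/x)$ on $\PP^1\setminus\{0,t,1,\infty\}$. These groups form a local system $\F*\G$ on $S$. We apply this operation to the inverse Galois problem.

A profinite group $H$ \emph{occurs regularly over $\QQ(t)$ with branch points in} a finite set $\mathbf u$ if there is a continuous homomorphism $\pi_1(\PP^1_\QQ\setminus\mathbf u)\to H$ which is surjective on the geometric fundamental group. Unless $H$ is procyclic, at least three branch points are needed.

Belyi \cite{Be1} realized classical groups with three branch points over cyclotomic fields. Over $\QQ$, many classical groups were obtained from rigidity and from Katz' middle convolution, see \cite{MM}, \cite{Ka2}, \cite{DR1}. Special linear groups are harder, because the arithmetic determinant has to be controlled. Dettweiler \cite[Thm.~II and Thm.~6.3.1]{D1} realized $\SL_{2n+1}(\FF_q)$ regularly over $\QQ(t)$ for
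$$q\equiv5\bmod 8,\qquad n>6+2\varphi((q-1)/4).$$
Dettweiler and Reiter \cite{DR2} realized $\SL_n(\FF_q)$ for odd $q>3$ and $n>8\varphi(q-1)+11$. Both results extend to the Witt ring $W(\FF_q)$. Further groups $\PSL_n(\FF_q)$ were recently realized over $\QQ$ by Nesterov \cite{Ne}.

In \cite{D1} and \cite{DR2}, the number of branch points grows linearly with $n$. If only $0,1,\infty$ are allowed, the inertia generators must lie in rational conjugacy classes. Applying the Frobenius of $\FF_q$ to a generating triple then preserves the three Jordan forms, but it changes the isomorphism class unless $q$ is prime. So linear rigidity is not available for such covers. They exist nonetheless:

\medskip\noindent{\bf Theorem I.} {\it Let $q$ be a prime power. For all sufficiently large $n$, the groups $\SL_n(\FF_q)$ and $\PSL_n(\FF_q)$ occur regularly over $\QQ(t)$ with branch points $0,1,\infty$.}\medskip

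Thus there is a Galois Belyi cover with group $\SL_n(\FF_q)$ which is defined over $\QQ$ together with its deck transformations. We know of no earlier realizations of these groups over $\QQ(t)$, for arbitrary $q$, with a bounded number of branch points.

Call a commutative ring $R$ \emph{admissible} if $R\otimes\QQ$ is reduced and $R$ is a finite algebra over $\prod_{p\in P}\ZZ_p$ for some finite set $P$ of primes. Examples are all finite commutative rings and the rings of integers of all finite extensions of $\QQ_p$. Thm.~I is a special case of our main result, see Section~\ref{secmain}:

\medskip\noindent{\bf Theorem II.} {\it For every admissible ring $R$ there is a number $n_0(R)$ such that, for all $n\ge n_0(R)$, the group $\SL_n(R)$ occurs regularly over $\QQ(t)$ with branch points $0,1,\infty$.}\medskip

The proof goes as follows. A curve in a unitary Shimura variety carries a local system over $R$ of rank $15$ which is not self-dual. We push it forward to $S$ along a Belyi map of controlled degree, and convolve the result $\F$ with a hypergeometric sheaf $\G$ of large rank. The convolution multiplies a certain matrix power series attached to $\F$ by a scalar series. It therefore preserves irreducibility, the ring of traces and the absence of invariant forms. The local monodromy at $1$ stays close to the identity, so a theorem of Guralnick and Saxl identifies the residual monodromy group. This step depends on the classification of finite simple groups. Finally, Laumon's product formula gives $\det((\F*\G)(1))=\det\F$. The use of this formula for determinants of convolutions is due to Dettweiler \cite{D2}.

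A known weight argument shows that the hypothesis on $R$ is necessary for torsion-free local rings, see Section~\ref{secconv}:

\medskip\noindent{\bf Theorem III.} {\it Let $R$ be a torsion-free complete noetherian local ring with finite residue field. If $\SL_n(R)$ occurs regularly over $\QQ(t)$ with finitely many branch points for some $n\ge2$, then $R$ is admissible.}\medskip

Some lower bound on $n$ is unavoidable in Thms.~I and II. A triple in rational classes of $\SL_2(\FF_q)$ with product $1$ generates a group with traces in the prime field, so $n=2$ is impossible unless $q$ is prime. The bound must also depend on $R$, since for fixed $n$ and large $a$ the group $\SL_n(\FF_2)^a$ is not generated by two elements. We do not obtain an explicit value of $n_0(R)$. In small rank, our results therefore do not replace those of \cite{D1} and \cite{DR2}.

\section{Preliminaries}

\subsection{Notation.}

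We fix a finite set $P$ of primes and put $Z=\prod_{p\in P}\ZZ_p$. The cyclotomic character is $\chi:G_\QQ\to Z^\times$, and $\Phi_d$ is the $d$-th cyclotomic polynomial. Local systems have free stalks, and groups act from the left.

For a finite cover $f$ of curves and a local system $\KK$ one has
\begin{equation}\label{eqind}
\det f_*\KK=(\det f_*\mathbf 1)^{\rk\KK}\otimes\Nm_f(\det\KK),
\end{equation}
where $\Nm_f$ is induced by the transfer. If $[\phi]$ denotes the character of order at most $2$ defined by $\sqrt\phi$, then $\Nm_f[\phi]=[\Nm_f\phi]$.

\begin{defn}
Let $R$ be a finite $Z$-algebra. A representation of a group on a free $R$-module $F$ is \emph{full} if the $Z$-span of its image in $\End_R(F)\times\End_R(F^*)$ is the whole ring.
\end{defn}

The reductions of a full representation modulo maximal ideals are absolutely irreducible.

\subsection{Coefficient rings.}

\begin{lem}\label{lemring}
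An admissible $Z$-algebra $R$ is a quotient of $\OO\otimes Z$, where $\OO$ is an order in a finite product of totally real number fields.
\end{lem}

\begin{proof}
Let $a\in R$, and let $R_p$ be the factor of $R$ at $p$. The minimal polynomial $\mu\in\ZZ_p[X]$ of $a$ in $R_p[1/p]$ is separable, and $p^e\mu(a)=0$ in $R_p$ for some $e$. Take a monic polynomial $\mu'$ which kills $a$ in $R_p$, and change it modulo $p^e$ so that $\phi_p=\mu\mu'$ is separable. Then $\phi_p(a)=0$ in $R_p$. We may take all $\phi_p$ of the same degree $d$.

Every congruence class of monic integral polynomials of degree $d$ contains one with $d$ distinct real roots, namely a bounded perturbation of $\prod_{i=1}^d(X-iN)$ for large $N$. Choose such a polynomial $\phi$ close to all $\phi_p$. By Newton's method, $\phi$ has a root in $\ZZ_p[X]/(\phi_p)$ which is congruent to $X$ modulo $p$. This root generates the ring, so $Z[a]$ is a quotient of $Z[X]/(\phi)$. Let $\OO$ be the tensor product of the rings $\ZZ[X]/(\phi)$, where $a$ runs through a finite set of generators of $R$.
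\end{proof}

Over an admissible ring, $\SL_n$ is generated by elementary matrices, so it carries surjections of such rings to surjections. It is therefore enough to prove Thm.~II for
$$R=\OO\otimes Z.$$
We assume that $R$ has this form in Sections~\ref{sec2}, \ref{sec3} and \ref{secmain}.

\subsection{Subgroups of linear groups.}

The following is a consequence of \cite[Thm.~7.1]{GS}.

\begin{prop}[Guralnick, Saxl]\label{propGS}
Let $n>10$, and let $H\le\GL_n(\bar\FF_p)$ be finite, irreducible, primitive and tensor indecomposable. Suppose that $H$ contains an element $g$ with $0<\rk(g-1)<\sqrt n/2$. Then $H$ has a normal subgroup which is a quasisimple classical group on its natural module, or an alternating group on its fully deleted permutation module.
\end{prop}

The next lemma is a variant of an argument of Boston \cite{Bo}. A prime on a group denotes its closed commutator subgroup.

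\begin{lem}\label{lemlift}
Let $(R_0,\m)$ be a finite local $\ZZ_p$-algebra with residue field $\kappa$, and let $n\ge5$. Let $\Gamma\le\GL_n(R_0)$ be a closed subgroup whose reduction contains $\SL_n(\kappa)$. If $\Gamma'\ne\SL_n(R_0)$, then there is a surjection $R_0\to\kappa[\epsilon]$, $\epsilon^2=0$, which maps a conjugate of $\Gamma$ into $\kappa[\epsilon]^\times\cdot\GL_n(\kappa)$.
\end{lem}

\begin{proof}
The Lie algebra $\mathfrak{sl}_n(\kappa)$ is perfect. Hence, by taking commutators, a closed subgroup of $\SL_n(R_0)$ which surjects onto $\SL_n(R_0/\m^2)$ is the whole group. So the image of $\Gamma'$ modulo $\m^2$ meets $\mathfrak{sl}_n(\kappa)\otimes\m/\m^2$ in a proper $\FF_p[\SL_n(\kappa)]$-submodule. The only simple quotient of $\mathfrak{sl}_n(\kappa)$ is its quotient by scalars, and this has endomorphism ring $\kappa$. Therefore $R_0$ has a quotient $R_1$ of length two over which the image of $\Gamma'$ is a central extension of $\SL_n(\kappa)$.

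This extension splits, because the Schur multiplier is trivial. The universal deformation ring of the natural representation of $\SL_n(\kappa)$ is $\kappa$, see \cite{Do}, \cite{EM}. So $R_1=\kappa[\epsilon]$, and after conjugation the image of $\Gamma''$ is the constant subgroup $\SL_n(\kappa)$. Its normalizer is $\kappa[\epsilon]^\times\cdot\GL_n(\kappa)$.
\end{proof}

\section{Convolution with hypergeometric sheaves}\label{sec2}

\subsection{Hypergeometric sheaves over $\QQ$.}\label{sechyp}

Let $\ell_1<\ell_2<\ell_3<\ell_4$ be odd primes outside $P$, let $M=\ell_3\ell_4$, and let $j\ge1$. The polynomials
$$b=\Phi_{M\ell_1}\Phi_{M\ell_2}^{\,j},\qquad c=\Phi_M^{(\ell_1-1)+j(\ell_2-1)}$$
are coprime modulo every $p\in P$. Their common degree
\begin{equation}\label{eqm}
m=\varphi(M)\bigl((\ell_1-1)+j(\ell_2-1)\bigr)
\end{equation}
is divisible by $4$. Let $B,B'$ be their companion matrices on $G=Z^m$. Then
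$$U:=B'B^{-1}=1+v\lambda$$
with unimodular $v\in G$, $\lambda\in G^*$ and $\lambda(v)=0$. The matrices $B,U,B'^{-1}$ are the local monodromies at $0,1,\infty$ of a representation $\rho$ of $\pi_1^\geo(S)$.

We use Levelt's theorem \cite[Prop.~3.3 and Thm.~3.5]{BH}, whose proof works over any field: two invertible matrices with coprime characteristic polynomials and with difference of rank one act absolutely irreducibly, and the pair is determined up to conjugacy by these polynomials.

\begin{prop}\label{propG}
The representation $\rho$ extends to a local system $\G$ on $S$ with the following properties.
\begin{enumerate}
\item There is a perfect alternating pairing $\G\otimes\G\to Z(-1)$, and $G/G^I\simeq Z(-1)$, where $I$ is the inertia group at $1$.
\item At almost all primes, $\G$ has good reduction and is pure of weight $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\pi_1(S)=\pi_1^\geo(S)\rtimes G_\QQ$, using the standard tangential base point at $1$. An element $\sigma\in G_\QQ$ raises the inertia generator at $1$ to its cyclotomic power, and does the same up to conjugacy at $0$ and $\infty$. This preserves $b$ and $c$. By Levelt's theorem, $\rho$ is isomorphic to its $\sigma$-conjugate over $Z\otimes\QQ$. There is a unique intertwiner $\rho(\sigma)$ which fixes $v$. It is integral, since $\rho$ is residually irreducible. By uniqueness and compactness, this defines a continuous extension of $\rho$.

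In the same way $\rho$ is geometrically self-dual. The form is alternating, because it is preserved by a transvection in characteristic zero, and $\lambda$ is proportional to the pairing with $v$. Now $\rho(\sigma)U\rho(\sigma)^{-1}=U^{\chi(\sigma)}$ gives the first claim.

Let $\ell$ be a prime dividing none of the numbers $|\GL_m(\FF_p)|$, $p\in P$. The geometric representation factors through the prime-to-$\ell$ quotient of $\pi_1^\geo(S)$, on which inertia at $\ell$ acts trivially \cite[XIII]{SGA}. So $\rho$ kills this inertia group, and $\G$ has good reduction. An irreducible lisse sheaf on a curve over a finite field is pure if its determinant is pure \cite[Thm.~VII.6]{Lf}. Since $\det\G=\chi^{-m/2}$, the weight is $1$.
\end{proof}

\subsection{The monodromy of the convolution.}

\begin{ass}\label{ass}
Let $\F$ be a local system of $R$-modules on $S$, with stalk $F$ of rank $k\ge2$ and monodromy tuple $(A,T,(AT)^{-1})$ at $0,1,\infty$. We assume:
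\begin{enumerate}
\item[(a)] The geometric monodromy representation is full.
\item[(b)] $F_1:=\im(T-1)$ is a free direct summand of $F$, of rank $D$.
\item[(c)] $A^e$ and $(AT)^e$ are unipotent for some $e$ prime to $\ell_4$.
\end{enumerate}
\end{ass}

Let $\V=\F*\G$ be the parabolic cohomology of the variation $\F(x)\otimes\G(t/x)$ over $S$. It is lisse, and its geometric monodromy can be computed topologically. This is \cite[Thm.~3.2]{DW}, applied to the underlying $\ZZ_p$-sheaves; see also \cite[Sections 2.1, 2.2 and 4.1]{D1}.

\begin{prop}\label{propmat}
The stalk of $\V$ is the free $R$-module
$$V(F)=F\oplus(F_1\otimes_ZG)$$
of rank $n=k+Dm$. Up to scalars, two generators of the topological fundamental group of $S$ act by
$$\tilde A(x,y)=\bigl(Ax,\;By+(T-1)Ax\otimes v\bigr),\qquad \tilde T=1+\iota\pi,$$
where $\iota:F_1\to V(F)$ and $\pi:V(F)\to F_1$ are given by
$$\iota(w)=(-w,\,w\otimes v),\qquad \pi(x,y)=\lambda(y)-(T-1)x.$$
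\end{prop}

\begin{proof}
Take $0<t<1$ and standard loops $\alpha_1,\dots,\alpha_4$ around $0,t,1,\infty$. They act on $F\otimes G$ by
$$M_1=A\otimes B'^{-1},\quad M_2=1\otimes U,\quad M_3=T\otimes1,\quad M_4=(AT)^{-1}\otimes B.$$
A parabolic cocycle is a tuple of affine maps $a_i(u)=M_iu+\delta_i$ with $a_1a_2a_3a_4=1$ and $\delta_i\in\im(M_i-1)$. Cohomologous tuples are those conjugate under a translation. By (c), $M_1-1$ and $M_4-1$ are invertible. So each class has a unique representative with $\delta_1=0$, and $\delta_2=x\otimes v$ and $\delta_3=y\in F_1\otimes G$ can be chosen freely.

The loops of $t$ around $0$ and $1$ act through the pure braids which send $(a_1,a_2,a_3)$ to
\begin{align*}
&(a_1,\;a_2,\;h^{-1}a_3h),&&h=a_1a_2,\\
&(a_1,\;ha_2h^{-1},\;ha_3h^{-1}),&&h=a_2a_3,
\end{align*}
respectively. Afterwards the linear parts are restored by a tensor product of automorphisms of $F$ and $G$. These are unique up to scalars, by irreducibility.

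In the first case we conjugate by $A\otimes1$. This gives $\delta_2'=Ax\otimes v$ and $\delta_3'=(1\otimes B)(\delta_3+(M_3-1)M_1\delta_2)$. Since $BB'^{-1}v=v$, we obtain $\tilde A$. In the second case the linear parts are unchanged, and
$$\delta_3'=\delta_3+(M_2-1)\delta_3-(M_3-1)\delta_2=y+\pi(x,y)\otimes v.$$
As $a_2a_3$ is preserved, $\delta_2'=(x-\pi(x,y))\otimes v$.
\end{proof}

\subsection{Irreducibility.}

Hypergeometric sheaves are invertible for the multiplicative convolution, compare \cite[Chap.~8]{Ka1}. We need an integral form of this principle. The proof borrows the transfer function and the eigenvector test from linear systems theory.

\begin{prop}\label{propspan}
The operators $\tilde A,\tilde T$ on $V(F)\oplus V(F^*)$ generate
$$\End_R(V(F))\times\End_R(V(F^*))$$
as a $Z$-algebra.
\end{prop}

\begin{proof}
Within this proof, replace $R$ by $R\times R$ and $F$ by $F\oplus F^*$, and write $V=V(F)$. Then $A,T$ generate $\End_R(F)$ over $Z$. Put
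\begin{gather*}
\Theta_F=1-\sum_{i\ge1}z^i(T-1)A^i|_{F_1},\qquad
\Theta_G=1-\sum_{i\ge1}z^i\lambda(B^iv),\\
\Theta_V=1-\sum_{i\ge1}z^i\pi\tilde A^i\iota .
\end{gather*}
If $\tilde A^i\iota(w)=(x_i,y_i)$, then $x_i=-A^iw$ and $\sum z^iy_i=\Theta_Fw\otimes(1-zB)^{-1}v$. Applying $\pi$ gives
\begin{equation}\label{eqtheta}
\Theta_V=\Theta_G\Theta_F,\qquad \pi\iota=(T-1)|_{F_1}.
\end{equation}
The $Z$-algebra generated by the maps $(T-1)A^i|_{F_1}$, $i\ge0$, contains $(T-1)\End_R(F)|_{F_1}=\End_R(F_1)$. Since $\Theta_G\in1+zZ[[z]]$, the maps $\pi\tilde A^i\iota$ generate the same algebra. Hence the algebra generated by $\tilde A,\tilde T$ contains
$$\tilde A^i\,\iota\,\End_R(F_1)\,\pi\,\tilde A^{i'}\qquad(i,i'\ge0).$$

It remains to see that the images of the $\tilde A^i\iota$ span $V$ and that the coordinates of the $\pi\tilde A^i$ span $V^*$. By Nakayama's lemma we may work over the algebraic closure of a residue field. There we must exclude an eigenform of $\tilde A$ which kills $\im\iota$, and an eigenvector of $\tilde A$ in $\ker\pi$. In both cases the eigenvalue $\mu$ is also an eigenvalue of $\tilde A\tilde T$.

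We have $\det\Theta_V=\det(1-z\tilde A\tilde T)/\det(1-z\tilde A)$, and likewise for $F$ and $G$. By \eqref{eqtheta}, the characteristic polynomials of $\tilde A$ and $\tilde A\tilde T$ are
$$\det(z-A)\,b^D\qquad\text{and}\qquad\det(z-AT)\,c^D.$$
By (c), their common root $\mu$ is not a root of $bc$.

An eigenform as above therefore vanishes on $F_1\otimes G$. So it is an eigenform of $A$ which kills $F_1$, contrary to the irreducibility of $F$. An eigenvector $(x,y)$ as above satisfies $Ax=\mu x$ and $(T-1)x=\lambda(y)$. Hence $By=\mu U^{-1}y$, that is, $B'y=\mu y$. Thus $y=0$ and $Tx=x$, so $x=0$.
\end{proof}

\subsection{The monodromy group.}

\begin{thm}\label{thmbig}
Fix $\ell_1,\dots,\ell_4$ and $\F$ as in Assumption~\ref{ass}. Suppose that $j$ is sufficiently large and that its $p$-part is at most $k$ for every $p\in P$. Then the geometric monodromy group of $\F*\G$ contains $\SL_n(R)$.
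\end{thm}

\begin{proof}
Let $\Gamma$ be the closure of $\langle\tilde A,\tilde T\rangle$ in $\GL(V(F))$. Scalars do not affect commutators, so it is enough to prove $\Gamma'=\SL_n(R)$. We take $j>k$ and $n>\max(10,4D^2)$.

For a homomorphism $\sigma:R\times R\to\bar\FF_p$, let $V_\sigma$ be the corresponding reduction of $V(F)\oplus V(F^*)$. It is irreducible by Prop.~\ref{propspan}, and $\tilde T-1$ has rank $D$ on it. By Poincar\'e duality and the self-duality of $\G$, the dual of $V_\sigma$ is a character twist of $V_{\sigma^*}$, where $\sigma^*$ is $\sigma$ composed with the exchange of the two factors.

By (c), the $R[\tilde A]$-module $V(F)$ is the direct sum of $F$ and $D$ copies of $R[z]/(b)$. Thus the Jordan blocks of $\tilde A$ on $V_\sigma$ have length at most $k$ or exactly $j$, and length $1$ occurs. The eigenvalues of the blocks of length $j$ form the set $E$ of primitive $M\ell_2$-th roots of unity. Since $M\ell_2$ is squarefree, $E$ is not stable under multiplication by any scalar $\ne1$.

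\smallskip
\emph{Step 1: If $V_\sigma\simeq V_\tau\otimes\theta$ for a character $\theta$, then $\sigma=\tau$.}
The eigenvalue $1$ of $\tilde T$ has multiplicity $>n/2$, so $\theta$ is trivial on this generator. On the other generator its value stabilizes $E$. So $\theta=1$. Comparing traces and using Prop.~\ref{propspan} gives $\sigma=\tau$.

\smallskip
\emph{Step 2: $V_\sigma$ is primitive.}
Suppose that the group permutes the summands of a direct decomposition transitively. Consider a cycle of $\tilde A$ on the summands, of length $p^ad$ with $p\nmid d$. On the sum of these summands, all Jordan blocks of $\tilde A$ have length divisible by $p^a$, and the Jordan form is invariant under multiplication by $d$-th roots of unity. Hence $p^a\le k$ and $d\le k+M(\ell_1+\ell_2)$. So the cycle lengths are bounded independently of $j$.

The summands moved by $\tilde T$ have total dimension at most $2D$. If there are any, then every cycle of $\tilde A$ contains one, and $n$ is bounded. For large $j$, therefore, $\tilde T$ fixes all summands and $\tilde A$ has a single cycle. The blocks of length $1$ force $a=0$, and the property of $E$ forces $d=1$.

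\smallskip
\emph{Step 3: $V_\sigma$ is tensor indecomposable.}
Suppose that $V_\sigma=V_1\otimes V_2$ as a projective representation, with $2\le\dim V_1\le\dim V_2$. If $\tilde T$ moves the line of some $u\in V_1$, then $\tilde T-1$ is injective on $u\otimes V_2$. This is impossible, as $D<\sqrt n$. So the projective group on $V_1$ is cyclic, contrary to irreducibility.

\smallskip
\emph{Step 4: For each residue field $\kappa$ of $R$, the reduction of $\Gamma$ contains $\SL_n(\kappa)$.}
Apply Prop.~\ref{propGS}. If the normal subgroup is alternating, symplectic, orthogonal or unitary, then on it $V_\sigma^*$ is isomorphic to a Galois conjugate of $V_\sigma$. By Schur's lemma the same holds on the whole group up to a character. This contradicts Step~1. So the normal subgroup is conjugate to some $\SL_n(\kappa_0)$. By the same argument, the Frobenius of $\kappa_0$ fixes $\kappa$. Comparing orders proves the claim.

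\smallskip
\emph{Step 5: $\Gamma'$ surjects onto $\SL_n(R_0)$ for each local factor $R_0$ of $R$.}
Otherwise Lemma~\ref{lemlift} gives a quotient $\kappa[\epsilon]$ and a basis in which
$$\tilde A=(1+a\epsilon)A_0,\qquad \tilde T=(1+a'\epsilon)T_0,\qquad A_0,T_0\in\GL_n(\kappa).$$
On the primary component of $\Phi_{M\ell_1}$, both $\tilde A$ and $A_0$ have order prime to $p$. So $a=0$. If $x+\epsilon y\in\ker\pi$, then $a'x=(1-T_0)y$. These vectors $x$ fill a space of dimension $n-D>D$, so $a'=0$. Thus both generators are defined over $\kappa$, contrary to Prop.~\ref{propspan}.

\smallskip
\emph{Step 6: Conclusion.}
Each $\SL_n(R_0)$ is perfect and is an extension of $\PSL_n(\kappa)$ by a prosolvable group. So $\PSL_n(\kappa)$ is its only simple quotient. Suppose that $\Gamma'$ does not surject onto the product of two such factors. By Goursat's lemma, their projective reductions agree on $\Gamma'$ up to a field isomorphism, conjugation and duality. They then agree on $\Gamma$, because the image of $\Gamma'$ has trivial centralizer. This contradicts Step~1. Finally, a closed subgroup of a finite product of perfect profinite groups which surjects onto every pair of factors is the whole product.
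\end{proof}

\section{The underlying local systems}\label{sec3}

\subsection{A local system on a curve.}

\begin{prop}\label{propseed}
There exist a smooth projective geometrically connected curve $C$ over $\QQ$, a point $c_0\in C(\QQ)$, and a local system $\W$ of $R$-modules of rank $6$ on a dense open subset of $C$, such that $\W$ and $\LL:=(\wedge^2\W)(-1)$ have the following properties.
\begin{enumerate}
\item The geometric monodromy group of $\W$ is $\SL_6(R)$. All local monodromies are unipotent. The one at $c_0$ is an elementary matrix with a unit off the diagonal.
\item $\det\LL$ is trivial. The determinant of the inertia invariants of $\LL$ at $c_0$ is a power of $\chi$.
\item At almost all primes, $\LL$ has good reduction and is pure of weight $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose an imaginary quadratic field $K$ in which all $p\in P$ split, and put $\OO'=\OO\otimes O_K$. Then $\OO'\otimes Z=R\times R$. Choose a prime $\nu\ge3$ outside $P$ and an elliptic curve $E_0$ over $\QQ$. Over $\QQ((u))$, let $J$ be the product of $E_0^2$ and the Tate curve with parameter $u^\nu$. The principal polarization of $J$ and the positive form $\mathrm{Tr}(a\bar a')$ on $\OO'$ polarize the abelian variety $J\otimes\OO'$. Its $\nu$-torsion comes from the $\QQ$-group scheme
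$$H=(\ZZ/\nu\times\mu_\nu\times E_0[\nu]^2)\otimes\OO'.$$

Consider abelian varieties of this dimension with a polarization of this degree, an $\OO'$-action on which the Rosati involution is complex conjugation, and an $\OO'$-linear isomorphism of the $\nu$-torsion with $H$. They have a fine moduli scheme over $\QQ$ whose components are smooth and quasi-projective, see \cite[\S5]{Ko}; using $H$ in place of a constant group only twists the level structure. Let $X$ be the component containing the point $\xi\in X(\QQ((u)))$ just constructed. It is geometrically connected, because $\QQ$ is algebraically closed in $\QQ((u))$.

The complex manifold $X(\CC)$ is the quotient of a hermitian symmetric domain by a group $\Delta$, see \cite{Sh}. Here $\Delta$ is the principal congruence subgroup of level $\nu$ in the unitary group of $\OO'^6$, for the skew-hermitian extension of the standard symplectic form on $\ZZ^6$. A root of unity congruent to $1$ modulo $\nu$ equals $1$. So the elements of $\Delta$ have determinant $1$, and the quasi-unipotent ones are unipotent. The signature is $(3,3)$ at every real place. By strong approximation, $\Delta$ is dense in the special unitary group over $\OO'\otimes Z$, which is $\SL_6(R)$.

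Let $\W$ be the summand of the $Z$-adic Tate module of the universal family which belongs to the first factor of $R\times R$. Its geometric monodromy group is $\SL_6(R)$, and its fibre at $\xi$ is the Tate module of $J$ tensored with $R$. Hence $\det\W=\chi^3$, and $\det\LL=(\det\W)^5\chi^{-15}$ is trivial. Inertia at $u=0$ acts on $\W$ by an elementary matrix with entry $\nu\in R^\times$. The quotient of $\LL$ by its invariants is a Tate twist of two copies of the Tate module of $E_0$, tensored with $R$. So its determinant is a power of $\chi$.

Take a smooth projective compactification $\bar X$ of $X$ with normal crossings boundary. The point $(\xi,u)$ of $X\times\mathbb G_m$ defines a smooth formal arc in $\bar X\times\PP^1$. After blowing up its closed point finitely many times, the arc meets the boundary transversally at a smooth rational point $c_0$. Let $C$ be a curve cut out by general hypersurfaces over $\QQ$ of large degree through $c_0$. By the theorems of Bertini and Lefschetz, $C$ is smooth, geometrically connected and transversal to the boundary at $c_0$, and restriction to $C$ preserves the geometric monodromy group. By Abhyankar's lemma, the local monodromy and the Galois module of invariants at $c_0$ are the same along $C$ as along the arc. All local monodromies on $C$ are quasi-unipotent, hence unipotent. The last claim holds because $\W$ comes from an abelian scheme.
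\end{proof}

\subsection{Belyi maps of controlled degree.}

We adapt Belyi's constructions \cite{Be1}, \cite{Be2}. Keeping one point away from the branch locus is an idea of Mochizuki \cite{Mo}. The non-archimedean way of doing so follows Scherr and Zieve \cite{SZ}.

\begin{lem}\label{lembelyi}
Let $\Sigma\subset\PP^1(\bar\QQ)$ be finite and Galois stable, and let $y\in\PP^1(\QQ)\setminus\Sigma$. There is a map $g:\PP^1\to\PP^1$ over $\QQ$ of odd degree such that $g(y)=\infty$, while $g(\Sigma)$ and the branch points of $g$ lie in $\ZZ$.
\end{lem}

\begin{proof}
Let $d$ be the number of irrational points of $\Sigma$, and choose a prime $\ell>d+1$. Move $y$ to $\infty$, scale $\Sigma$ into the algebraic integers, and apply $x\mapsto x/(1+\ell x)$. Now $y\in\QQ$ is not integral at $\ell$, while all finite points of $\Sigma$ are. We reduce $d$ and preserve this situation.

Let $\phi$ be the monic polynomial whose roots are the irrational points. If $d$ is odd, put $g=\phi$. If $d>0$ is even, choose $a\in\ZZ$ such that $\phi'(a)$ is an $\ell$-adic unit, and put
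$$g=\bigl(x-a-\phi(a)/\phi'(a)\bigr)\,\phi .$$
Then $g'(a)=0$. In both cases $g$ is monic and $\ell$-integral, of odd degree prime to $\ell$, and has fewer than $d$ irrational critical points. Its finite critical values are $\ell$-integral, and $g(y)$ is not. Replace $y$ by $g(y)$, and $\Sigma$ by the union of $g(\Sigma)$ and the branch points of $g$. Once $d=0$, a M\"obius transformation finishes the proof.
\end{proof}

\begin{prop}\label{propbelyi}
Let $d_0\in\{1,2\}$. There exist a character $\eta$ of $G_{\QQ(C)}$ with values $\pm1$, an odd prime $s$, and maps $h:C\to\PP^1$ and $\beta:\PP^1\to\PP^1$ over $\QQ$ with the following properties.
\begin{enumerate}
\item The degree of $h$ is an odd multiple of $d_0$, and $h(c_0)=\infty$. If $d_0=2$, then $\det h_*\eta$ is trivial.
\item The map $h$ sends its own ramification points, those of $\eta$, and the punctures $\ne c_0$ of $\LL$ to zeros or poles of $\beta$.
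\item One has $\beta(\infty)=1$, with ramification index $s$. All other critical points of $\beta$ are zeros or poles.
\item The orders of the zeros and poles of $\beta$ have no common divisor. The degree of $\beta$ exceeds $s$ and is prime to
$$D:=4+15(s-1)\deg h.$$
\end{enumerate}
\end{prop}

\begin{proof}
Embed $C$ by a large odd multiple of $c_0$. A general pencil of hyperplanes gives a map $w:C\to\PP^1$ of odd degree whose fibre through $c_0$ is reduced and contains no other puncture. If $d_0=1$, put $h_0=w$ and $\eta=1$.

If $d_0=2$, first make a general change of coordinate on the $w$-line. Put $h_0=w-1/w$, and let $\eta$ be the pullback of $\det(w_*\mathbf 1)\otimes[w^2+1]$. The fibre of $h_0$ through $c_0$ is again reduced, and contains no other puncture and no ramification point of $\eta$. Since $\deg w$ is odd, $\det w_*\eta=[w^2+1]$. For the quadratic map $x=w-1/w$, both the discriminant and the norm of $w^2+1$ equal $x^2+4$. So $\det h_{0*}\eta$ is trivial by \eqref{eqind}.

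Apply Lemma~\ref{lembelyi} with $y=h_0(c_0)$ and with $\Sigma$ the image of the other punctures and of the ramification points of $h_0$ and $\eta$. Put $h=g\circ h_0$. If $d_0=2$, then $h_{0*}\eta$ has even rank, so its determinant stays trivial under direct images. This proves the first claim.

Let $a_1<\dots<a_s$ be integers which include $g(\Sigma)$ and the branch points of $g$. We may take $s$ to be an odd prime. This fixes the even number $D$. Choose $a_0<a_1$ congruent to $a_1$ modulo a high power of $D$, and put
$$\beta=\prod_{i=0}^s(x-a_i)^{r_i},\qquad r_i=r\prod_{i'\ne i}(a_i-a_{i'})^{-1},$$
where $r\in\QQ^\times$ makes the $r_i$ integers without common divisor. Then $\sum r_i=0$ and $\beta'/\beta=r/\prod(x-a_i)$. This gives the second and third claims.

By the choice of $a_0$, the numbers $r_0,r_1$ are prime to $D$, and $r_2,\dots,r_s$ are divisible by $D$. Moreover $r_0r_1<0$. Hence $\deg\beta=\sum_{r_i>0}r_i$ is prime to $D$. Finally, $\deg\beta=\frac12\sum|r_i|\ge1+2(s-1)>s$.
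\end{proof}

\subsection{The direct images.}

For $N\ge1$, let $f_N=(\beta\circ h)^N$, the $N$-th power of the function $\beta\circ h$. Put
$$\F_N=f_{N*}(\LL\otimes\eta)|_S,\qquad k_1=15\deg h\,\deg\beta .$$
This is a local system of rank $k_1N$. By Prop.~\ref{propbelyi},
\begin{equation}\label{eqgcd}
k_1/d_0\ \text{ is odd and prime to }D.
\end{equation}
By \eqref{eqind}, $\det\F_N$ has values $\pm1$, and it is trivial if $d_0=2$.

\begin{prop}\label{propF}
If $\ell_4>k_1$ and $\ell_4\nmid N$, then $\F_N$ satisfies Assumption~\ref{ass}, with $D$ as in Prop.~\ref{propbelyi}.
\end{prop}

\begin{proof}
For (c), take for $e$ twice the least common multiple of the ramification indices of $f_N$.

The cokernel of $T-1$ is the sum of the inertia coinvariants of $\LL$ at the points of $f_N^{-1}(1)$. They are free, of rank $11$ at $c_0$ and of rank $15$ elsewhere. Exactly $\deg h$ of these points are ramified, each with index $s$. This proves (b).

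For (a), note first that $\wedge^2R^6$ is a full representation of $\SL_6(R)$. Indeed, $\wedge^2\FF_p^6$ and its dual are absolutely irreducible and non-isomorphic. So $\SL_6(Z)$ spans $M_{15}(Z)\times M_{15}(Z)$, and elementary matrices supply arbitrary entries from $R$.

Write $F=\bigoplus_{i\in\Omega}L_i$, where $\Omega$ is a fibre of $f_N$. Let $\Pi=\pi_1^\geo(S)$, let $\Pi_0$ be the kernel of its action on $\Omega$, and let $\gamma\in\Pi$ be the loop around $1$. Let $\Omega_0\subset\Omega$ be the $s$-cycle of $\gamma$ belonging to $c_0$. The element $\gamma^s\in\Pi_0$ acts on $L_i$ as the local monodromy at $c_0$ if $i\in\Omega_0$, and trivially otherwise. This local monodromy normally generates $\SL_6(R)$. Since $\Pi_0$ is normal in $\Pi$, every $L_i$ is a full representation of $\Pi_0$.

Let $\Lambda$ be the $Z$-span of $\Pi_0$ on $F\oplus F^*$, and let $I_i\subset\Lambda$ be the annihilator of $L_i\oplus L_i^*$. It suffices to show that these ideals are pairwise comaximal. For then $\Lambda$ contains all block diagonal endomorphisms, and $\Pi$ permutes the blocks transitively.

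Consider the $\Pi$-invariant equivalence relation on $\Omega$ generated by the pairs with $I_i+I_{i'}\ne\Lambda$. If $i\in\Omega_0$ and $i'\notin\Omega_0$, then $\gamma^s-1$ lies in $I_{i'}$ and generates the unit ideal modulo $I_i$. So $\Omega_0$ is a union of classes. As $s$ is prime, either the relation is trivial or $\Omega_0$ is a class.

Assume the latter. On the fibre $\Omega'$ of $\beta^N$, the element $\gamma$ acts as a single $s$-cycle, whose support $\Omega_0'$ is the image of $\Omega_0$. It fixes all points of $\Omega$ above its fixed points in $\Omega'$. A conjugate of $\gamma$ which fixes a point of $\Omega_0'$ therefore fixes a point of $\Omega_0$. Hence it stabilizes $\Omega_0$ and $\Omega_0'$. Being an $s$-cycle, it fixes $\Omega_0'$ pointwise.

Thus the supports of the conjugates of $\gamma$ partition $\Omega'$ into sets of size $s$, each stable under $\gamma$. The corresponding intermediate cover is unramified over $\mathbb G_m$. So $\beta^N$ is a power of a rational function of degree $s$ over $\bar\QQ$. By the coprimality of the $r_i$, the divisor of this function is an integral multiple of that of $\beta$. This contradicts $\deg\beta>s$.
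\end{proof}

\subsection{The determinant.}

\begin{thm}\label{thmdet}
Under the assumptions of Prop.~\ref{propF}, the sheaf $\V=\F_N*\G$ satisfies
$$\det(\V(1))=\det\F_N.$$
\end{thm}

\begin{proof}
By Hilbert's irreducibility theorem it is enough to compare the two characters at each $t\in S(\QQ)$. Since $R$ is reduced and torsion-free, we may extend scalars along a homomorphism $R\to\bar\QQ_p$. Put
$$Y=C\setminus\bigl(f_N^{-1}\{0,t,\infty\}\cup\{c_0\}\bigr),\qquad \KK=\LL\otimes\eta\otimes\G(t/f_N).$$
The stalk $\V_t$ is the parabolic cohomology of $\KK$ on $Y_{\bar\QQ}$. It is pure of weight $2$ by \cite[Thm.~3.2.3]{De2}.

The sheaf $\KK$ has no inertia invariants or coinvariants above $0$ and $\infty$. So its cohomology with compact supports is concentrated in degree $1$, and there is an exact sequence
$$0\to(L^{I_{c_0}}\otimes\eta_{c_0}\otimes\G_t)\oplus(\F_{N,t}\otimes G^I)\to H^1_c(Y_{\bar\QQ},\KK)\to\V_t\to0,$$
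where $L^{I_{c_0}}$ denotes the inertia invariants of $\LL$ at $c_0$. Recall that $m$ is even. By Props.~\ref{propG} and \ref{propseed}, the left term has determinant $\det\F_{N,t}$, up to a power of $\chi$.

Let $\ell$ be a large prime which is congruent to $1$ modulo $\ell_3$ or modulo $\ell_4$. We claim that
\begin{equation}\label{eqdet}
\det(\Frob_\ell,\,H^1_c(Y_{\bar\QQ},\KK))\in\ell^{\ZZ}.
\end{equation}
Reduce modulo $\ell$. The dimension of $H^1_c$ is even, since $\KK$ is tame of even rank. By Laumon's product formula \cite[Thm.~3.2.1.1]{La}, the determinant is a power of $\ell$ times a product of local constants. At points of $Y$ these are powers of $\ell$, since $\det\KK$ is a power of $\chi$. At a point $x\notin Y$ the constant is $\varepsilon_0(\KK_x)$, where $\KK_x$ is the representation of the decomposition group. We use the following properties, see \cite[\S5]{De1} and \cite[3.1.5]{La}:
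\begin{itemize}
\item $\varepsilon_0$ is multiplicative in exact sequences;
\item if $W'$ is unramified, then $\varepsilon_0(W\otimes W')/\varepsilon_0(W)^{\dim W'}$ is an integral power of $\det(\Frob,W')$;
\item $\varepsilon_0(W)\varepsilon_0(W^*)\in\ell^{\ZZ}\cdot(\det W)(-1)$.
\end{itemize}
The semisimplification of $\LL_x$ is unramified with trivial determinant. Hence $\varepsilon_0(\KK_x)=\varepsilon_0(W_x)^{15}$, where $W_x=(\eta\otimes\G(t/f_N))_x$.

The semisimplification of $W_x$ has the form $W\oplus W^*(-1)$. If inertia acts unipotently, this follows because Frobenius acts by a symplectic similitude. Above $0$ and $\infty$, consider the corresponding local representation of $\G$ itself. The orders of its inertia eigenvalues are multiples of $M$, and no power of $\ell$ is $-1$ modulo $M$. So there is a Frobenius-stable set of eigenvalues containing exactly one member of each pair $\{\zeta,\zeta^{-1}\}$. The sum of their generalized eigenspaces is an invariant Lagrangian subspace.

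As $m/2$ is even, $\eta$ does not contribute to $\det W$. So $\det W$ has odd order on inertia, and $(\det W)(-1)=1$. This proves \eqref{eqdet}.

The character $\det(\V_t(1))\otimes\det\F_{N,t}^{-1}$ thus takes a value in $\ell^\ZZ$ at $\Frob_\ell$. By purity this value is $1$. By Chebotarev's theorem, the character is trivial on the Galois groups of $\QQ(\zeta_{\ell_3})$ and of $\QQ(\zeta_{\ell_4})$. These two subgroups generate $G_\QQ$.
\end{proof}

\section{Applications to the inverse Galois problem}

\subsection{Special linear groups as Galois groups.}\label{secmain}

\begin{proof}[Proof of Thm.~II]
By Lemma~\ref{lemring} we may assume $R=\OO\otimes Z$. We treat odd $n$ with $d_0=1$ and even $n$ with $d_0=2$. Prop.~\ref{propbelyi} then determines $k_1$ and $D$. Choose primes $\ell_1<\dots<\ell_4$ outside $P$, larger than $k_1$ and $D$, and congruent to $-1$ modulo $k_1$. By \eqref{eqm} and Prop.~\ref{propmat}, if $\ell_4\nmid N$ then
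$$\rk(\F_N*\G)=k_1N+aj+a',$$
where
$$a=D\varphi(M)(\ell_2-1),\qquad a'=D\varphi(M)(\ell_1-1).$$
Both $a$ and $a'$ are even, and $\ell_4\nmid a$. By \eqref{eqgcd}, $\gcd(k_1,a)=d_0$.

Given $n$, we can therefore solve
$$n=k_1N+aj+a',\qquad N\equiv1\bmod\ell_4,\qquad 1\le N\le a\ell_4$$
in integers. We may replace $(N,j)$ by $(N+ia\ell_4,\,j-ik_1\ell_4)$. For each $p\in P$, at most one class of $i$ modulo $p$ makes the $p$-part of $j-ik_1\ell_4$ larger than that of $k_1$. Choose $0\le i<\prod_{p\in P}p$ outside these classes.

As $n$ grows, $N$ stays in a fixed finite set and $j$ tends to infinity. By Prop.~\ref{propF} and Thm.~\ref{thmbig}, for large $n$ the geometric monodromy group of
$$(\F_N*\G)(1)\otimes\det\F_N$$
contains $\SL_n(R)$. By Thm.~\ref{thmdet}, the determinant of this sheaf is $(\det\F_N)^{n+1}$. It is trivial for odd $n$ because $\det\F_N$ has order at most $2$, and for even $n$ because $d_0=2$. So its geometric and arithmetic monodromy groups on $S$ both equal $\SL_n(R)$.
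\end{proof}

\subsection{Necessity of the condition on the ring.}\label{secconv}

The following argument is the usual rigidity argument for arithmetic local systems, compare \cite{dJ} and \cite{Li}.

\begin{proof}[Proof of Thm.~III]
Let $\kappa$ be the residue field, of characteristic $p$, and let $\rho:\pi_1(Y)\to\SL_n(R)$ be a regular realization, with $Y\subset\PP^1_\QQ$ open. Choose a rational base point. Choose a prime $\ell\nmid|\GL_n(\kappa)|$ modulo which the base point and the punctures remain distinct. By the specialization theorem \cite[XIII]{SGA}, the geometric representation descends to $Y_{\bar\FF_\ell}$. Choosing a lift of Frobenius extends it to a continuous representation $\pi_1(Y_{\FF_\ell})\to\SL_n(R)$.

The residue field $E$ of a maximal ideal of $R[1/p]$ is finite over $\QQ_p$. If the local ring there is not a field, then $R[1/p]$ surjects onto $E[\epsilon]$. This gives a Frobenius-invariant class in $H^1(Y_{\bar\FF_\ell},\End\,\rho_E)$. The class is nonzero, because the traces of geometric elements exhaust $R$. But $\rho_E$ is pure of weight $0$ by \cite[Thm.~VII.6]{Lf}, so this cohomology group has weights $\ge1$ by \cite[Cor.~3.3.5]{De2}. This is a contradiction.

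Hence $R[1/p]$ is a finite product of finite extensions of $\QQ_p$. Its compact subring $R$ is finite over $\ZZ_p$.
\end{proof}

\begin{rem}
De Jong's conjecture \cite{dJ} asserts that continuous representations of $\pi_1(Y_{\FF_\ell})$ over local fields of characteristic $p\ne\ell$ have finite geometric image; see \cite{Ga} for odd $p$. It implies that $R/pR$ is finite in the situation above. Wherever the conjecture holds, Thm.~III is therefore true without the assumption that $R$ is torsion-free.
\end{rem}

\end{document}
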